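\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}

\title{\textbf{Generic steady-state and periodic turnpikes:\\ Ma\~n\'e's conjecture beyond the $C^2$ topology}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study fully actuated nonlinear optimal control problems on a closed manifold of any dimension, with autonomous or time-periodic data, and with no smallness assumption or convexity in the state. We prove that adding to the cost a suitable potential, arbitrarily small in the H\"older norm $C^{2,1/10}$, makes the long-time optimal regime a single hyperbolic steady-state or periodic orbit, and that this persists under further perturbation. This is Ma\~n\'e's conjecture in the $C^{2,1/10}$ topology. For periodic data, we deduce a global exponential turnpike estimate for the state, the control and the adjoint state. The proof makes the action convex along long stretches of optimal trajectories, and then compares return times at exponentially small scales.
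\end{abstract}

\textbf{Keywords:} Turnpike property, periodic optimal control, Mather measures, Ma\~n\'e's conjecture, closing lemma.\\

\textbf{AMS subject classifications:} 49N20, 49K15, 37J51, 37C20.

\section{Introduction}

The word turnpike comes from mathematical economics. It describes optimal trajectories that, on a long time interval, forget their boundary data and stay most of the time near one distinguished regime. This regime is traditionally a steady-state, although Samuelson \cite{Sa} already considered periodic ones. See \cite{TZs} for a survey.

Exponential turnpike estimates were proved for linear quadratic problems in \cite{PZ} and, locally, for nonlinear ones in \cite{TZ}. Tr\'elat, Zhang and Zuazua \cite{TZZ} treated Hilbert spaces and found a periodic turnpike for linear quadratic problems with periodic targets. They asked for a nonlinear periodic theorem and for results free of smallness assumptions. Periodic coefficients were later allowed in \cite{TZeZ}, and large initial data, with small targets, in \cite{Pi,Bu}. For large nonlinear data, one does not even know what the turnpike is: it may be quasi-periodic or chaotic (Example~\ref{ex}). The natural question is what it is for a typical cost.

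For fully actuated systems, this question is a conjecture of Ma\~n\'e \cite{Ma1,Ma2}: for a generic potential $V$, the minimizing measure of a Tonelli Lagrangian $L+V$ should be carried by a hyperbolic equilibrium or periodic orbit. Figalli and Rifford \cite{FR} proved density in the $C^1$ topology, and obtained $C^2$-small closing potentials under regularity assumptions on a critical subsolution. In the $C^2$ topology, Contreras \cite{C24} settled the case of hyperbolic Ma\~n\'e sets and hence, by \cite{CFR}, the case of surfaces.

The $C^2$ topology is a threshold. Closing a gap of size $r$ costs an action of order $r^2$, which is also the height of a $C^2$-bounded bump of width $r$. A $C^{2,\alpha}$-bounded bump has height only $r^{2+\alpha}$, so that this scale invariance is lost. For the Hamiltonian vector field, it is the step from the $C^1$ perturbations of Pugh's closing lemma \cite{Pu} to $C^{1,\alpha}$ perturbations.

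Our first result (Theorem~\ref{th1}) crosses this threshold: Ma\~n\'e's conjecture holds in the $C^{2,1/10}$ topology, in every dimension and without any hyperbolicity assumption. We know of no earlier result of this generality in a topology finer than $C^2$. Our second result (Theorem~\ref{th2}) is the time-periodic version, with an exponential estimate valid for all initial states. For fully actuated systems in finite dimension and a generic cost, it answers the two questions of \cite{TZZ} recalled above.

Part of the method comes from ergodic optimization. Locking an almost closed orbit by a channel, and cutting it at its close self-approaches, are ideas of \cite{YH,QS,C16,HLMXZ,C24}. That a path without repetitions is determined by the set it visits was used by Bressaud and Quas \cite{BQ}. We also use a smooth variational principle in the spirit of \cite{BP}, and the last step follows Contreras and Iturriaga \cite{CI}. The new points are a potential that creates exponential contraction on long stretches of minimizing orbits, and a resampling argument showing that nearby minimizing orbits rarely separate. Together they produce an almost closed orbit whose gap is smaller than its self-distance by a fixed power.

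Section~\ref{main} states the results and Section~\ref{proofs} contains the proofs.

\section{Main results}\label{main}

Throughout, $M$ is a closed connected Riemannian manifold of dimension $m\geq1$, with distance $d$. We set $\T=\mathbb R/\mathbb Z$ and $\alpha=1/10$.

\subsection{Generic turnpike for autonomous problems}

\paragraph{The dynamical problem $(OCP^T_V)$.}
Let $f$ be a smooth vector field on $M$. Let $f^0:TM\to\mathbb R$ be smooth and superlinear in $u$, with $\partial^2_{uu}f^0$ positive definite. For $V\in C^2(M)$, $T\geq1$ and $y_0\in M$, consider
$$(OCP^T_V)\qquad\min\int_0^T\big(f^0(y,u)+V(y)\big)\,dt,\qquad \dot y=f(y)+u,\quad y(0)=y_0,$$
with $u\in T_yM$ and a free final state. Then $L(y,v)=f^0(y,v-f(y))$ is an arbitrary smooth Tonelli Lagrangian. Optimal solutions exist and solve the Euler--Lagrange equation of $L+V$, the adjoint state being $\lambda=\partial_vL(y,\dot y)$. We write $X^T=(y^T,u^T,\lambda^T)$ for any optimal triple, and fix a Riemannian distance $D$ on $TM\oplus T^*M$.

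\paragraph{The ergodic problem.}
Let $J(V)$ be the limit, as $T\to\infty$, of the optimal value divided by $T$. It is the minimum of $\int(L+V)\,d\mu$ over the probability measures invariant under the Euler--Lagrange flow \cite{Mat}. The minimizers are the \emph{Mather measures}, and we call \emph{Mather orbits} the orbits in their supports.

\paragraph{The turnpike property.}

\begin{theorem}\label{th1}
There is an open set $\mathcal O\subset C^2(M)$ such that every smooth potential is a limit, for the $C^{2,\alpha}$ norm, of smooth elements of $\mathcal O$, and such that, for every $V\in\mathcal O$, the Mather measure is unique and one of the following holds.
\begin{itemize}
\item It is carried by a hyperbolic steady-state $X_s$, and there are $C,\nu>0$ such that
$$D(X^T(t),X_s)\leq C\big(e^{-\nu t}+e^{-\nu(T-t)}\big),\qquad t\in[0,T],$$
for all $T$, $y_0$ and all optimal triples.
\item It is carried by a closed orbit, hyperbolic in its energy level. For every $\eta>0$, the time spent by $X^T$ at distance more than $\eta$ from this orbit is bounded uniformly in $T$, $y_0$ and $X^T$.
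\end{itemize}
\end{theorem}

\begin{remark}
Thus $\mathcal O$ is open and dense in the closure of $C^\infty(M)$ for the $C^{2,\alpha}$ norm. The proof also shows that the Aubry set of $L+V$ is this single orbit.
\end{remark}

\begin{example}\label{ex}
Take $f^0=\frac12|u|^2$ and any vector field $f$. For $V=0$, every invariant measure of $\dot y=f(y)$ is optimal, however complicated, so that a genericity assumption is necessary. By Theorem~\ref{th1}, some arbitrarily $C^{2,\alpha}$-small state cost selects one steady or periodic regime.
\end{example}

\subsection{Generic periodic exponential turnpike}

Let now $f$, $f^0$ and $V$ also depend on $t\in\T$. We assume in addition that
$$|\partial_tL|\leq C\big(1+|\partial_vL\cdot v-L|\big),$$
which makes the flow complete and holds when $f^0$ is quadratic in $u$. The above definitions are unchanged, the flow acting on $\T\times TM$.

\begin{theorem}\label{th2}
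There is an open set $\mathcal O\subset C^2(\T\times M)$ such that every smooth potential is a limit, for the $C^{2,\alpha}$ norm, of smooth elements of $\mathcal O$, and such that, for every $V\in\mathcal O$:
\begin{itemize}
\item The Mather measure is unique and is carried by a hyperbolic periodic extremal $\bar X$, of integer period $p\geq1$.
\item There are $C,\nu>0$ such that, for all $T$, $y_0$ and every optimal triple, one can find $k\leq p$, times $0=t_0<\dots<t_k=T$ and integers $j_1,\dots,j_k$ with
\begin{equation}\label{turn}
D\big(X^T(t),\bar X(t+j_i)\big)\leq C\big(e^{-\nu(t-t_{i-1})}+e^{-\nu(t_i-t)}\big),\qquad t\in[t_{i-1},t_i].
\end{equation}
\end{itemize}
\end{theorem}

\begin{remark}
If $p=1$, then \eqref{turn} is the estimate of \cite[Theorem 2]{TZZ}. If $p>1$, the turnpike has $p$ phases, and the initial and final conditions may prefer different ones. This is why interior layers are allowed.
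\end{remark}

\subsection{Conclusion and further comments}

A steady or periodic turnpike is generic in a topology strictly finer than $C^2$, with a H\"older exponent independent of the dimension. The limits of the result are as follows.
\begin{enumerate}
\item The exponent $1/10$ is not optimized. Our proof does not reach $C^3$, and says nothing about the $C^\infty$ form of the conjecture.
\item Full actuation is used in Lemmas~\ref{basic} and \ref{convex}, and finite dimension in the covering arguments. Underactuated systems and partial differential equations are not covered.
\item Near a closed orbit of an autonomous problem, an optimal trajectory may adjust its phase slowly. We claim no exponential rate in that case.
\end{enumerate}

\section{Proofs}\label{proofs}

Both theorems follow, in Section~\ref{s3}, from the next closing result, which is proved in Sections~\ref{s1} and \ref{s2}.

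\begin{proposition}\label{closing}
Let $L$ be a smooth autonomous Tonelli Lagrangian. There are smooth potentials, arbitrarily small in $C^{2,\alpha}(M)$, that have a constant or periodic Mather orbit.
\end{proposition}

\subsection{Preliminaries}\label{s1}

We use the following classical facts (see \cite{Mat,Ma2,Fa,C24}). A \emph{subaction} for $V$ is a function $w$ on $M$ such that the \emph{excess}
$$e_V(y;[a,b])=\int_a^b\big(L(y,\dot y)+V(y)-J(V)\big)\,dt-w(y(b))+w(y(a))$$
of every curve is nonnegative. Subactions exist, and we fix one, $w_V$. Mather orbits, and all orbits of the Aubry set, have zero excess for every subaction. A closed curve of zero excess is a Mather orbit. A curve of zero excess is an extremal with energy $\partial_vL\cdot v-L=V-J(V)$. Uniformly for $V$ bounded in $C^2$, subactions are Lipschitz, minimizers on intervals of length at least $1$ have bounded speed and, along a Mather orbit $x$,
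\begin{equation}\label{fathi}
\big|w(\exp_xz)-w(x)-\partial_vL(x,\dot x)\cdot z\big|\leq C|z|^2 .
\end{equation}

If $\min_yL(y,0)=J(0)$, then $V=0$ has a constant Mather orbit. We therefore assume that $\min_yL(y,0)>J(0)$, and choose $\eta_0>0$ such that
\begin{equation}\label{noeq}
L(y,0)+V(y)-J(V)\geq c>0\qquad\text{for all }V\in\mathcal V=\{\|V\|_{C^2}\leq\eta_0\}.
\end{equation}
Until Section~\ref{s3}, the positive constants $c,C$ depend only on $L$ and $M$. By the energy relation, Mather orbits for $V\in\mathcal V$ have speed bounded below, and their first three derivatives are bounded. After a linear change of time we may assume that they satisfy
\begin{equation}\label{straight}
d(x(t),x(t'))\geq c|t-t'|\qquad\text{for }|t-t'|\leq10 .
\end{equation}

\begin{lemma}\label{basic}
Let $U,V\in\mathcal V$ and let $x$ be a Mather orbit for $U$.
\begin{enumerate}
\item[(i)] Let $y=\exp_xz$ have bounded speed, with $|z|\leq c$ on an interval $I$ of length at most $2$. Reading $z$ in a parallel frame, we have
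$$c\int_I|\dot z|^2-C\max_I|z|^2\leq e_U(y;I)\leq C\max_I(|z|^2+|\dot z|^2).$$
\item[(ii)] If $y$ is a Mather orbit for $V$, then on $[t-20,t+20]$ the distance in $TM$ between $(x,\dot x)$ and $(y,\dot y)$ is at most
$$C\big(d(x(t),y(t))+e_U(y;[t,t+1])^{1/2}+\|V-U\|_{C^1}\big).$$
\end{enumerate}
\end{lemma}

\begin{proof}
Expand the action around $x$. By the Euler--Lagrange equation and \eqref{fathi}, the linear terms cancel those of $w_U$, and (i) follows from the convexity in $v$.

For (ii), we may assume that $|z(t)|$ is small, and by Gronwall's lemma it suffices to bound $\sigma=|\dot z(t)|$. We have $|\ddot z|\leq C(|z|+|\dot z|+\|V-U\|_{C^1})$. Fix a small $t_0>0$. If $\sigma$ exceeds a large multiple of $|z(t)|+\|V-U\|_{C^1}$, then $|\dot z|\geq\sigma/2$ and $|z|\leq3\sigma t_0$ on $[t,t+t_0]$. By (i), the excess is then at least $(ct_0-Ct_0^2)\sigma^2$.
\end{proof}

For $U=V$, this is Mather's graph theorem. The compact union $K_V\subset M$ of the Mather orbits carries a Lipschitz flow $\Phi^t$, and we identify Mather measures with its invariant probability measures.

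A \emph{chain} is a curve $\xi$ in $K_V$ that follows $\Phi$, except for a locally finite set of jumps. A \emph{cycle} is a chain with a period $p\geq1$, and its \emph{defect} is the sum of its jumps over a period. We set
$$\tau_V(\delta)=\inf\{\text{periods of cycles of defect at most }\delta\}.$$
This is finite and nonincreasing in $\delta$, and at least $10$ for small $\delta$ by \eqref{straight}. We use two operations.

\emph{Cutting.} If $s'\geq s+1$ and $d(\xi(s),\xi(s'))\leq r$, then $\xi|_{[s,s')}$ defines a cycle. Its defect is at most $r$ plus the sum of the jumps in $(s,s']$.

\emph{Smoothing.} Suppose that the jumps add up to at most $\delta\leq c$ on each unit interval. Divide time into equal steps of length in $[1,2]$, dividing the period if there is one. On each step interpolate, with a fixed cutoff, between the orbits through the two endpoints. The resulting curve $\gamma$ has three bounded derivatives, and bounded derivatives of all orders if $V=0$. On bounded intervals it is $C\delta$-close in $TM$ to the orbits followed by the chain. By Lemma~\ref{basic}, its excess on a step is at most $C$ times the square of the sum of the jumps there. In particular, a cycle of defect $\delta$ gives a closed curve of excess at most $C\delta^2$.

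\subsection{Proof of Proposition~\ref{closing}}\label{s2}

We first show that weak transverse convexity gives exponential contraction. Let $U,V\in\mathcal V$, with $U\in C^4$ and $V\in C^3$. Put $W=V-U$ and $N=1+\|U\|_{C^4}$, and let $0<\eps\leq1$. We say that a Mather orbit $x$ for $V$ is \emph{$\eps$-convex} on an interval $I$, relative to $U$, if:
\begin{enumerate}
\item[(a)] $|W-J(V)+J(U)|+|\nabla W|\leq c_0\eps$ along $x|_I$;
\item[(b)] $\nabla^2W(x(t))[\zeta,\zeta]\geq a(t)|\zeta|^2$ for all $\zeta\perp\dot x(t)$, where $\int a^+\geq\eps$ and $\int a^-\leq c_0\eps$ on every subinterval of length $3$;
\item[(c)] $N\,e_U(x;I)\leq c_0\eps^2$.
\end{enumerate}
The small constant $c_0$ is fixed by the next lemma.

\begin{lemma}\label{convex}
Let $x$ be $\eps$-convex on $I=[-n,n]$, with $n\geq10$. Suppose that an arc of a Mather orbit for $V$ is, up to parametrization, the graph $\exp_{x(t)}z(t)$, $t\in I$, where $z\perp\dot x$ and $|z|\leq\sigma$. If $\sigma(1+\|V\|_{C^3})\leq c_0\eps$, then
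$$|z(0)|\leq C\eps^{-1/2}e^{-c_0\sqrt\eps\,n}\,\sigma .$$
\end{lemma}

\begin{proof}
Put $\mathcal F(y,v,k)=\min_{\theta>0}\theta\,(L(y,v/\theta)+k)$. By \eqref{noeq}, it is smooth for $v\neq0$ and the relevant values of $k$. The integral of $\mathcal F(y,\dot y,V(y)-J(V))$ is the least action of $L+V-J(V)$ over the reparametrizations of $y$. Let $\mathcal L_V(t,z,\dot z)$ be this integrand for graphs over $x$, in a normally parallel frame, and let $Q_V$ be the second variation of $\int_I\mathcal L_V$ at $0$. Define $\mathcal L_U$ and $Q_U$ likewise. Since $\partial_k\mathcal F=1$ along $x$, (a) and (b) give
\begin{equation}\label{Q1}
Q_V[\zeta]\geq Q_U[\zeta]+\int_Ia|\zeta|^2-Cc_0\eps\|\zeta\|_{H^1}^2 .
\end{equation}

Let $\zeta\neq0$ be Lipschitz and vanish at $\pm n$, and let $g(s)$ be the $U$-excess of the graph of $s\zeta$, optimally parametrized. Then $g\geq0$, $g(0)\leq c_0\eps^2/N$, $g''(0)=Q_U[\zeta]$, and $|g^{(4)}|\leq CN\|\zeta\|_{W^{1,\infty}}^2\|\zeta\|_{H^1}^2$ as long as $s\zeta$ is small in $W^{1,\infty}$. Expanding $g(s)+g(-s)\geq0$ with $s^2\|\zeta\|_{W^{1,\infty}}^2=\sqrt{c_0}\,\eps/N$, we obtain
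\begin{equation}\label{Q2}
Q_U[\zeta]\geq-C\sqrt{c_0}\,\eps\big(\|\zeta\|_{W^{1,\infty}}^2+\|\zeta\|_{H^1}^2\big).
\end{equation}

By the graph theorem $|\dot z|\leq C|z|$, so the values of $|z|$ on an interval of bounded length are comparable. Set
$$\nu=c_0\sqrt\eps,\qquad\chi(t)=e^{-\nu|t|}\min(1,n-|t|),\qquad S=\int_Ie^{-2\nu|t|}|z|^2 .$$
The squared $H^1$ and $W^{1,\infty}$ norms of $\chi z$ are at most $CS$. By (b),
$$\int_Ia\chi^2|z|^2\geq(c-Cc_0)\eps S-C\sigma^2e^{-2\nu n}.$$
Both $0$ and $z$ are extremals of $\mathcal L_V$. Subtracting their equations and testing with $\chi^2z$ gives $|Q_V[z,\chi^2z]|\leq C\sigma(1+\|V\|_{C^3})S$. Hence
$$Q_V[\chi z]=Q_V[z,\chi^2z]+\int_I\dot\chi^2\,\partial^2_{\dot z\dot z}\mathcal L_V[z,z]\leq Cc_0\eps S+C\sigma^2e^{-2\nu n}.$$
With \eqref{Q1} and \eqref{Q2}, this gives $\eps S\leq C\sigma^2e^{-2\nu n}$ if $c_0$ is small. Finally $|z(0)|^2\leq CS$.
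\end{proof}

The next lemma reduces the proposition to a statement on return times.

\begin{lemma}\label{lock}
There is $r_1>0$ with the following property. Let $U\in C^4$, $\|U\|_{C^2}\leq\eta_0/2$ and $N=1+\|U\|_{C^4}$. If
$$\tau_U(r^{1.102})<2\tau_U(2r)\qquad\text{for some }r\leq r_1N^{-2},$$
then some smooth $V$ with $\|V-U\|_{C^{2,\alpha}}\leq Cr^{0.001}$ has a periodic Mather orbit.
\end{lemma}

\begin{proof}
Put $\delta=r^{1.102}$ and $\eps=r^{0.101}$. Take a cycle of defect at most $\delta$ and period $p<2\tau_U(2r)$. Two of its points whose times differ by at least $1$ modulo $p$ are more than $r$ apart. Otherwise, cutting would give two cycles of defect at most $2r$ and total period $p$. By \eqref{straight}, the smoothing $\gamma$ thus has an embedded tubular neighborhood of radius $2r'$, where $r'=cr$.

Let $\varrho$ be the distance to $\gamma$, and $W_0=\eps r'^2\psi(\varrho^2/r'^2)$. Here $\psi$ is smooth and nondecreasing, $\psi(s)=s$ for $s\leq1$, and $\psi$ is constant for $s\geq2$. The derivatives of $W_0$ of order $j\leq3$ are $O(\eps r^{2-j})$. Choose a smooth $V$ with $\|V-U-W_0\|_{C^3}\leq\delta^2/p$. By interpolation, $\|V-U\|_{C^{2,\alpha}}\leq Cr^{0.001}$.

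\emph{Step 1: Mather orbits for $V$ stay near $\gamma$.} Set $G(y;I)=e_U(y;I)+\int_IW_0(y)$ and $\varphi=w_V-w_U$. Since $W_0\geq0$, testing with $\gamma$ gives $|J(V)-J(U)|\leq C\delta^2/p$. Hence, for every curve and $I=[a,b]$,
\begin{equation}\label{G}
\big|e_V(y;I)-G(y;I)+\varphi(y(b))-\varphi(y(a))\big|\leq C_1\delta^2|I|/p .
\end{equation}
Two points $y,y'$ where $\varrho\leq r'$ can be joined in time at most $p+2$ by reaching $\gamma$, following it and leaving it. Estimating $G$ on this path by Lemma~\ref{basic}(i), and using $e_V\geq0$, we get
\begin{equation}\label{osc}
|\varphi(y')-\varphi(y)|\leq C\big(\delta^2+\varrho(y)^2+\varrho(y')^2\big).
\end{equation}

Let $x$ be a Mather orbit for $V$, and $s_0^2=2C_1\delta^2/\eps$. On an interval $I=[a,b]$ where $\varrho(x)\geq s_0$, we have $G(x;I)\geq2C_1\delta^2|I|$, so that $G(x;I)\leq2(\varphi(x(b))-\varphi(x(a)))$ by \eqref{G}. As $\varphi$ is bounded, every maximal such interval is bounded, and on it $G\leq Cs_0^2$ by \eqref{osc}.

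Suppose that $\varrho(x)$ reaches a value $s\in[4s_0,r']$, and consider a passage from $s/2$ to $s$ during which $\varrho\geq s/2$. If it lasts longer than a small constant $t_0$, then $\int W_0\geq\eps s^2t_0/4$. Otherwise, in time at most $t_0$, the distance from $x$ to a suitable Mather orbit for $U$ grows from at most $0.6s$ to $0.9s$, and Lemma~\ref{basic}(i) gives $e_U\geq s^2$. In both cases $\eps s^2\leq Cs_0^2$. Therefore, at all times,
$$\varrho(x)\leq s_1:=C\delta/\eps=Cr^{1.001}.$$

\emph{Step 2: $x$ is periodic.} By \eqref{G} and \eqref{osc}, $e_U(x;I)\leq Cs_1^2$ whenever $|I|\leq2/\eps$. By Lemma~\ref{basic}(ii), the velocity of $x$ is $Cr$-close to that of $\gamma$ at the nearest point. So $x$ winds around the tube, where $W_0=\eps\varrho^2$, and it is $c\eps$-convex on every such interval. The same orbit, taken one turn later, is a graph $z$ over $x$ on $\mathbb R$, with $|z|\leq Cs_1$. Since $s_1(N+\eps/r)/\eps$ is small for small $r_1$, Lemma~\ref{convex} applies with $n=1/\eps$ around every time, and gives $\sup|z|\leq\frac12\sup|z|$. Thus $z=0$ and $x$ is periodic.
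\end{proof}

We now create convexity on stretches that are much longer than the contraction time $\eps^{-1/2}$.

\begin{lemma}\label{wells}
There is a sequence of numbers $\eps\to0$ and of smooth potentials $V_1$, with $\|V_1\|_{C^{2,\alpha}}\to0$ and $\|V_1\|_{C^4}\leq\eps^{-30}$, having the following property. Put $\ell=\eps^{-5/8}$. Let $V\in C^3$ satisfy $\|V-V_1\|_{C^2}\leq\eps^{30}$, and let $\mu$ be a Mather measure for $V$. Then the points whose orbit is $c\eps$-convex on $[0,2\ell]$, relative to $U=0$, have measure $1-o(1)$, uniformly in $V$ and $\mu$.
\end{lemma}

\begin{proof}
Write $\tau=\tau_0$. In each of two cases we construct $V_1\geq0$, at a scale $r$, with derivatives of order $j\leq4$ bounded by $Chr^{-j}$, where $h=r^{2.101}$. This gives the bounds on its norms. We also construct a closed curve on which the mean value per unit time of $e_0+\int V_1$ is at most $CA$, for some $A\geq\eps^{30}$. Then $|J(V)-J(0)|\leq CA$, and by invariance of $\mu$,
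$$\int\Big(e_0(x;[0,1])+\int_0^1V_1(x)\,dt\Big)d\mu\leq CA .$$
By Markov's inequality, outside a set of measure $o(1)$,
\begin{equation}\label{cheap}
e_0(x;I)+\int_IV_1(x)\,dt\leq E:=A\ell\log(1/\eps),\qquad I=[-10,2\ell+10].
\end{equation}
In both cases we shall have $A+h/r=o(\eps)$ and $E=o(\eps^2)$, which give (a) and (c). It remains to construct $V_1$ and to deduce (b) from \eqref{cheap}.

\medskip
\emph{Case 1: $\tau(\delta)\geq\delta^{-1/6}$ for arbitrarily small $\delta$.} Let $p\geq1$ be the least time such that some Mather orbit $x_0$ for the potential $0$ satisfies $d(x_0(p),x_0(0))\leq\delta$. Then $p\geq\delta^{-1/6}$. By minimality and \eqref{straight}, the arc $x_0([0,p-1])$ has an embedded tube of radius $2r$, with $r=c\delta$. In this tube, let $s$ be the parameter of the nearest point of the arc, and $\varrho$ the distance to it. Put $\eps=r^{0.101}$, so that $h=\eps r^2$, and
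$$V_1=h\big(1-\beta(s)(1-\psi(\varrho^2/r^2))\big)\ \text{ in the tube},\qquad V_1=h\ \text{ elsewhere}.$$
Here $\psi$ is nondecreasing, with $\psi(u)=u/2$ for $u\leq1$ and $\psi=1$ for $u\geq2$. The cutoff $\beta$ equals $1$ on $[3,p-4]$ and $0$ outside $[2,p-3]$. The smoothing of the cycle $x_0|_{[0,p)}$ meets $\{V_1>0\}$ only for a bounded time. We can thus take $A=\delta^{13/6}$, and then $E=O(r^{2.103})=o(h)$.

Let $x$ satisfy \eqref{cheap}, and let $t_0$ be a small constant. Each subinterval of length $t_0$ contains a time at which $V_1(x)\leq h/100$, hence $\varrho\leq r/5$ and $s\in[2,p-3]$. By Lemma~\ref{basic}(ii), the velocity of $x$ is then $Cr$-close to that of $x_0$. So $x$ remains in $\{\varrho\leq r\}$ on $[-5,2\ell+5]$, with $\dot s$ close to $1$, and $s\in[3,p-4]$ on $[0,2\ell]$. There $V_1=\eps\varrho^2/2$, which gives (b).

\medskip
\emph{Case 2: $\tau(\delta)<\delta^{-1/6}$ for all small $\delta$.} Fix finitely many charts, with coordinates $(s,\eta)\in(-1,1)\times\{|\eta|<3\}\subset\mathbb R\times\mathbb R^{m-1}$, in which $\dot s\geq c$ along the orbits of $K_0$. By compactness, we can arrange that each orbit meets one of the discs $\{s=0,\,|\eta|<1\}$ in every unit time interval. Let $C_3$ be a large constant depending on these charts.

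There are arbitrarily small $\rho$ such that
\begin{equation}\label{reg}
\tau(\rho^{1.6})\leq\rho^{-0.105}\,\tau(C_3\rho).
\end{equation}
Otherwise $\delta^{1/6}\tau(\delta)$ would at least double from $\delta=C_3\rho$ to $\delta=\rho^{1.6}$, for every small $\rho$, and would be unbounded. For such a $\rho$, put
$$\delta=\rho^{1.6},\qquad\eps=\rho^{1.2},\qquad r=\rho^{1.105}/16,\qquad\Delta=cr/\rho,$$
where the constant in $\Delta$ is small. Let $\gamma$ be the smoothing of a cycle of defect at most $\delta$ and period $p\leq2\tau(\delta)\leq2\rho^{-4/15}$.

\emph{Clusters.} Work in one chart. The curve $\gamma$ crosses $\{s=0,\,|\eta|\leq2\}$ at most $Cp$ times. So there is $R\in[1.1,1.9]$ such that no crossing satisfies $||\eta|-R|\leq\rho^{0.3}$. Call \emph{inner} the crossings with $|\eta|<R$, and the corresponding strands $s\mapsto\eta_j(s)$ of $\gamma$ in the slab $|s|\leq\Delta$. By the graph theorem, any two strands satisfy
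\begin{equation}\label{slope}
|\eta_i'-\eta_j'|\leq C(|\eta_i-\eta_j|+\delta).
\end{equation}
In particular, inner strands stay $\rho^{0.3}$-far from the other ones.

The crossings in a ball of radius $2\rho$ cut the cycle into cycles of defect at most $C_3\rho$. By \eqref{reg}, there are at most $2\rho^{-0.105}=\rho/(8r)$ of them. Start with a closed ball of radius $8r$ around each inner crossing. Whenever two balls meet, replace them by one that contains both and whose radius is the sum of their radii. By the preceding count, no radius ever exceeds $\rho$. We end with disjoint balls $B(z_i,R_i+8r)$, where $R_i+8r\leq\rho$, such that the balls $B(z_i,R_i)$ cover the inner crossings.

Let $z_i(s)$ be the translate, with $z_i(0)=z_i$, of one of the strands of the $i$-th ball. By \eqref{slope} and the choice of $\Delta$, throughout the slab the inner strands stay in the balls $B(z_i(s),R_i+r)$, and the balls $B(z_i(s),R_i+7r)$ stay disjoint.

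\emph{The potential.} Take a cutoff $\psi_1$, equal to $1$ on $(-\infty,5]$ and to $0$ on $[6,\infty)$. Take a smooth nondecreasing $\psi_2$ that vanishes on $(-\infty,1]$, is convex on $(-\infty,5]$, is constant on $[6,\infty)$ and has $\psi_2(2)=1$. With $u=|\eta-z_i(s)|$, set
$$Y(s,\eta)=\frac\eps\Delta\,u^2\,\psi_1\Big(\frac{u-R_i}r\Big)+h\,\psi_2\Big(\frac{u-R_i}r\Big)\qquad\text{for }u\leq R_i+7r,$$
and $Y=h\psi_2(6)$ outside these balls. Then $Y\geq h$ outside the balls of radii $R_i+2r$, and $\partial^2_{\eta\eta}Y\geq2\eps/\Delta$ inside the balls of radii $R_i+5r$. Define
$$V_1=h\,b+\sum_{\text{charts}}\beta(s/\Delta)\,\chi\,Y .$$
Here $\beta$ is a fixed nonnegative bump supported in $(-1,1)$. The cutoff $\chi$ equals $1$ within $\rho^{1/2}$ of the inner strands and $0$ beyond $2\rho^{1/2}$. The cutoff $b$ equals $0$ within $\rho^{0.9}$ of $\gamma$ and $1$ beyond $2\rho^{0.9}$. The derivative bounds hold because $\eps\rho^2/\Delta\leq h$. Each crossing costs $\gamma$ at most $C\eps\rho^2$, so we can take $A=\rho^{3.2}$. Therefore
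$$E\asymp\rho^{2.45}\log(1/\rho),\qquad h\Delta\geq\rho^{2.43},\qquad\eps^2=\rho^{2.4},\qquad h/r\leq\rho^{1.21}.$$

\emph{Verification of (b).} Let $x$ satisfy \eqref{cheap}. In each unit interval it comes within $2\rho^{0.9}$ of $\gamma$. By Lemma~\ref{basic}(ii), it follows pieces of $\gamma$ within $C\rho^{0.9}$ in $TM$. So near each of its passages through a slab, $\chi$ is identically $0$ or identically $1$. Moreover, each interval of length $3$ contains a complete passage with $\chi=1$.

Such a passage lasts a time of order $\Delta$. Since $E=o(h\Delta)$, at some moment $x$ lies in a ball $B(z_i(s),R_i+2r)$. Lemma~\ref{basic}(ii) now shows that its slope differs from $z_i'$ by at most $C\rho$ during the whole passage. Hence $x$ stays in $B(z_i(s),R_i+3r)$. The same lemma shows that $x$ stays within $C\rho$ of $\gamma$ on $[0,2\ell]$, so that $b$ vanishes near it.

Let $\zeta=(\zeta_s,\zeta_\eta)\perp\dot x$. As $\dot x$ is nearly parallel to $(1,z_i')$, we have $|\zeta_\eta-z_i'\zeta_s|\geq c|\zeta|$. During the passage, the Hessian of $\beta(s/\Delta)Y$ on $\zeta$ is thus at least
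$$\Big(c\,\beta(s/\Delta)\frac\eps\Delta-\frac{Ch}{r\Delta}\Big)|\zeta|^2 .$$
Over the passage, the first term has integral at least $c\eps$, and the second $O(h/r)=o(\eps)$. This proves (b).
\end{proof}

A further, much smaller perturbation forces all chains with small jumps to have nearly the same statistics.

\begin{lemma}\label{stable}
There is $\kappa>0$ with the following property. For $V_1$ smooth with $\|V_1\|_{C^2}\leq\eta_0/4$, and $0<\theta\leq c$, there are $V$ with $\|V-V_1\|_{C^4}\leq C\theta$ and a Mather measure $\mu$ for $V$ such that
\begin{equation}\label{stab}
\Big|\frac1n\,\mathbb E\int_0^n\phi(\xi(t))\,dt-\mu(\phi)\Big|\leq C\theta^{-1/2}\delta^\kappa .
\end{equation}
Here $\phi$ is any $1$-Lipschitz function, and $\xi$ is any random chain in $K_V$ whose law is invariant under the time shift by $n\geq1$ and whose jumps add up to at most $\delta\leq c$ on each unit interval.
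\end{lemma}

\begin{proof}
Let $\|\cdot\|$ be the norm of a Sobolev space $H^q(M)$ compactly embedded in $C^4$. The function $J$ is $1$-Lipschitz for the uniform norm. Hence $Z\mapsto J(V_1+Z)+\|Z\|^2/(2\theta)$ has a minimizer $Z$, and $\|Z\|\leq C\theta$. Put $V=V_1+Z$. For $\phi\in H^q$,
$$J(V+\phi)\geq J(V)-\langle Z,\phi\rangle/\theta-\|\phi\|^2/(2\theta).$$
Let $\mu'$ be the mean occupation measure of the smoothing of $\xi$. Then $J(V+\phi)\leq J(V)+C\delta^2+\mu'(\phi)$. Replacing $\phi$ by its real multiples and optimizing gives
$$|\mu'(\phi)+\langle Z,\phi\rangle/\theta|\leq C\theta^{-1/2}\delta\|\phi\| .$$
For any Mather measure $\mu$, the same argument with $\delta=0$ gives $\mu(\phi)=-\langle Z,\phi\rangle/\theta$. Finally, a $1$-Lipschitz function of mean zero is uniformly within $Cs$ of a function of norm at most $Cs^{-q}$. Taking $s=\delta^\kappa$, with $\kappa=1/(q+1)$, proves \eqref{stab}.
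\end{proof}

Let $V,\mu,\theta$ be as in Lemma~\ref{stable}. Put $B=(m+5)/\kappa$ and $\delta_2=\delta_1^B$, where $\delta_1\leq\min(c,\theta)$. Partition $M$ into the Voronoi cells of a maximal $\delta_2/2$-separated set. Cells have diameter at most $\delta_2$, and a ball of radius $2\delta_2$ meets a bounded number of them. Given $\ell\geq1$, call a cell $P$ \emph{coherent} if there is a Borel set $P'\subset P\cap K_V$, with $\mu(P')\geq\mu(P)/2$, such that
$$d(\Phi^tx,\Phi^ty)\leq2\sqrt{\delta_1}\qquad\text{for all }x,y\in P',\ t\in[0,2\ell].$$

\begin{lemma}\label{coherent}
There is $C_2$ with the following property. Put $k=\lceil C_2\log(1/\delta_1)\rceil$ and $n=2k\ell$. If $n\leq\delta_1^{-1/4}$ and $\tau_V(C_2\delta_1)>n+1$, then the coherent cells have total measure at least $4/5$.
\end{lemma}

\begin{proof}
Consider the following Markov chain. Draw a point with law $\mu$ and follow the flow for a time $2\ell$. Then jump to a point drawn from $\mu$ conditioned on the current cell, and repeat. Let $\omega$ be the path on $[0,n)$, and let $P_0,\dots,P_k$ be the cells at the times $0,2\ell,\dots,n$. Each $\omega(t)$ has law $\mu$. Let $\omega'$ be a copy of $\omega$, conditionally independent given $(P_0,P_k)$.

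\emph{Step 1: $\omega$ and $\omega'$ visit nearly the same set.} Fix a $1$-Lipschitz function $\phi$, and write $\Sigma(\omega)=\int_0^n\phi(\omega)\,dt$. Run the stationary Markov chain of the cells at the times in $n\mathbb Z$. Fill each block with two conditionally independent paths, and keep the one with the smaller $\Sigma$. This gives a chain with jumps at most $\delta_2$, whose law is invariant under the shift by $n$. On it, the mean of $\phi$ is $\mu(\phi)-\mathbb E|\Sigma(\omega)-\Sigma(\omega')|/(2n)$. By \eqref{stab},
$$\mathbb E|\Sigma(\omega)-\Sigma(\omega')|\leq Cn\theta^{-1/2}\delta_2^\kappa\leq C\delta_1^{m+3}.$$
Apply this to $\phi=(2\delta_1-d(\cdot,z))^+$, for $z$ in a $\delta_1$-net with at most $C\delta_1^{-m}$ points. If a point of $\omega$ is more than $3\delta_1$ away from the image of $\omega'$, then for one such $z$ we have $\Sigma(\omega)\geq c\delta_1^2$ and $\Sigma(\omega')=0$. This event therefore has probability at most $C\delta_1$.

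\emph{Step 2: they visit it in the same order.} Outside that event, choose for each integer $j<n$ a time $s_j$ with $d(\omega(j),\omega'(s_j))\leq3\delta_1$, and $s_0=0$. Continue $\omega'$ by the flow after time $n$. Then $\omega'(s_{j+1})$ and $\omega'(s_j+1)$ are $C\delta_1$-close. If $|s_{j+1}-s_j-1|\geq1$, cutting gives a cycle of period at most $n+1$ and defect at most $C\delta_1+k\delta_2$. This is excluded when $C_2$ is large. So $|s_{j+1}-s_j-1|\leq C\delta_1$ by \eqref{straight}, and
\begin{equation}\label{close}
d(\omega(t),\omega'(t))\leq Cn\delta_1\leq\sqrt{\delta_1}\qquad\text{on }[0,n).
\end{equation}

\emph{Step 3: counting.} Let $\mathcal B$ be the event that at least $k/10$ of the cells $P_0,\dots,P_{k-1}$ are not coherent. Fix a deterministic path. Given the past, a segment of $\omega$ that starts in a non-coherent cell stays within $\sqrt{\delta_1}$ of that path with probability at most $1/2$. Conditioning successively, the probability that $\mathcal B$ occurs and that $\omega$ stays within $\sqrt{\delta_1}$ of the path is at most $2^{-k/10}$.

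The law of $\omega'$ given $\omega$ depends only on $(P_0,P_k)$, which takes at most $C\delta_2^{-2m}$ values. Summing over these values, $\mathcal B$ and \eqref{close} occur together with probability at most $C\delta_2^{-2m}2^{-k/10}$. So $\mathbb P(\mathcal B)\leq C\delta_1$ if $C_2$ is large. The measure of the non-coherent cells is the expected proportion of such cells among $P_0,\dots,P_{k-1}$, which is at most $1/10+C\delta_1$.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition~\ref{closing}}]
Take $(\eps,V_1)$ from Lemma~\ref{wells}, with $\eps$ small, and then $V,\mu$ from Lemma~\ref{stable}, with $\theta=\eps^{31}$. Then $\|V\|_{C^{2,\alpha}}\to0$ and $1+\|V\|_{C^4}\leq2\eps^{-30}$. It suffices to show that, for small $\eps$, Lemma~\ref{lock} applies to $U=V$.

Suppose not, and write $\tau=\tau_V$. Since $2^{1/7}>1.102$, we have $\tau(\delta^{2^{1/7}})\geq2\tau(\delta)$ for all $\delta\leq\eps^{61}$. By iteration,
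\begin{equation}\label{growth}
\tau(e^{-s'})\geq\tfrac12\,(s'/s)^7\,\tau(e^{-s})\qquad\text{for }s'\geq s\geq61\log(1/\eps).
\end{equation}
Put
$$\ell=\eps^{-5/8},\qquad\delta_1=\exp(-\eps^{-1/9}),\qquad\delta_2=\delta_1^B,\qquad\delta_3=\delta_2^B .$$
By \eqref{growth}, $\tau(C_2\delta_1)\geq c\,\eps^{-7/9}/\log^7(1/\eps)$, whereas the number $n$ of Lemma~\ref{coherent} is $O(\eps^{-5/8-1/9})$. As $5/8+1/9<7/9$, that lemma applies.

Take a cycle of defect at most $\delta_3$ and period $p\leq2\tau(\delta_3)$. By \eqref{stab}, applied to the distance to this cycle, its $\delta_2$-neighborhood has measure $1-o(1)$. This neighborhood meets at most $Cp/\delta_2$ cells. Those among them of measure less than $c\delta_2/p$ have total measure at most $1/10$. By Lemma~\ref{wells}, the coherent cells for which $P'$ contains no point with a $c\eps$-convex orbit have total measure $o(1)$. Hence there is a coherent cell $P$ such that $\mu(P')\geq c\delta_2/p$, and such that some orbit $x$ starting in $P'$ is $c\eps$-convex on $[0,2\ell]$.

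Every orbit starting in $P'$ is a graph of size at most $C\sqrt{\delta_1}$ over $x|_{[0,2\ell]}$. Apply Lemma~\ref{convex}, with $U=0$, on this interval. It shows that $\Phi^\ell P'$ lies within
$$\delta_4=\exp(-c\,\eps^{-1/8})$$
of the arc $x([\ell-1,\ell+1])$.

By \eqref{straight}, the sets $\Phi^{\ell+t}P'$ are pairwise disjoint when $t\in[0,1]$ runs over the multiples of $C\delta_2$. Their union $\Omega$ has measure at least $c/p$, and lies within $C\delta_4$ of $x([\ell-1,\ell+2])$. Among the sets $\Phi^{10j}\Omega$, $0\leq j\leq Cp$, two must intersect. So some point of $\Omega$ returns to $\Omega$ after a time in $[10,Cp]$. Changing this time by at most $3$, we obtain a cycle with a single jump, of size at most $C\delta_4$. Thus
$$\tau(C\delta_4)\leq C\tau(\delta_3).$$
On the other hand, \eqref{growth} gives $\tau(C\delta_4)\geq c\,\eps^{-7(1/8-1/9)}\,\tau(\delta_3)$. This is a contradiction for small $\eps$.
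\end{proof}

\subsection{Proofs of Theorems~\ref{th1} and \ref{th2}}\label{s3}

In the time-periodic case, subactions are functions on $\T\times M$. The facts recalled at the beginning of Section~\ref{s1} remain true, except for the energy relation, provided that the Lipschitz bound is asserted only for a weak KAM solution $w_V$ (see \cite{Mat,CIS,Be}). Lemma~\ref{basic}(i) holds with the same proof. Let $H$ be the Hamiltonian of $L$. Then $J(V)$ is the largest constant for which $\partial_tw+H(t,y,\partial_yw)\leq V-J(V)$ has an almost everywhere Lipschitz solution, and these solutions are subactions. The same holds in the autonomous case, without $\partial_tw$.

\begin{lemma}\label{per}
Proposition~\ref{closing} holds for time-periodic Lagrangians, with potentials on $\T\times M$.
\end{lemma}

\begin{proof}
Normalize $J(0)=0$, and let $R$ bound the Lipschitz constant of $w_V$ for $\|V\|_{C^2}\leq1$. On $T^*(\T\times M)$, consider the autonomous Tonelli Hamiltonian
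$$\hat H(t,y,\pi_0,\pi)=e^{\pi_0+H(t,y,\pi)}-1+\vartheta(\pi_0^2+|\pi|^2),$$
where $\vartheta\geq0$ is smooth, convex, nondecreasing and nonconstant, and vanishes on $[0,(R+1)^2]$. Let $\hat J$ be the corresponding optimal mean cost. The function $w_0$ shows that $\hat J(0)\geq0$, and $\hat J(0)>0$ would imply $J(0)>0$. So $\hat J(0)=0$.

Proposition~\ref{closing} gives an arbitrarily small $\hat V$ with a constant or periodic Mather orbit. Put $V=\log(1+\hat V-\hat J(\hat V))$, which is smooth and small in $C^{2,\alpha}$. A subaction for $\hat V$ satisfies $\partial_tw+H\leq V$, so that $J(V)\geq0$. It follows that $w_V$ is a subaction for $\hat V$.

By \eqref{fathi}, the momentum of the Mather orbit is $(\pi_0,\pi)=dw_V$, and so lies where $\vartheta=0$. Along this orbit, $\dot t=e^{\pi_0+H}>0$, $dy/dt=\partial_\pi H$ and $\pi_0+H=V$. Parametrized by $t$, it is a curve of integer period with
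$$\oint(L+V)\,dt=\oint(\pi\,dy+\pi_0\,dt)=\oint dw_V=0 .$$
Hence $J(V)=0$, and this curve is a periodic Mather orbit.
\end{proof}

\begin{proof}[\textbf{Proof of Theorems~\ref{th1} and \ref{th2}}]
Let $\mathcal O$ be the $C^2$-interior of the set of potentials that satisfy the conclusions. Apply Proposition~\ref{closing} or Lemma~\ref{per} to $L+V_0$, for any smooth $V_0$. We obtain a smooth $U$, arbitrarily close to $V_0$ in $C^{2,\alpha}$, with a constant or periodic Mather orbit $\gamma$. By \eqref{fathi}, its trace $\Gamma$, in $M$ or in $\T\times M$, is a point or an embedded circle. Let $\Psi\geq0$ be smooth, vanish exactly on $\Gamma$ and be transversally nondegenerate there. It suffices to show that $V_*=U+\eta\Psi$ belongs to $\mathcal O$ for each $\eta>0$. Note that $J(V_*)=J(U)$, that $w_U$ is a subaction for $V_*$, and that $\gamma$ is still a Mather orbit.

\emph{Step 1: hyperbolicity.} The second variation of $L+V_*$ along $\gamma$ is at least a positive multiple of $\int|\zeta|^2$ on compactly supported variations. For an autonomous closed orbit, we mean here the form $Q_{V_*}$ on transverse variations, as in Lemma~\ref{convex}. A bounded Jacobi field, multiplied by a cutoff $\chi(t/n)$, has second variation $O(1/n)$, and must therefore vanish. Hence $\gamma$ is hyperbolic.

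By the local theory of hyperbolic orbits, $\gamma$ has a neighborhood $\mathcal N$ in phase space with the following property. For $V$ close to $V_*$ in $C^2$, exactly one orbit $\gamma_V$ stays in $\mathcal N$, and it is hyperbolic. For an autonomous closed orbit, this refers to the energy level of the curves of zero excess. In the other cases, an extremal that stays in $\mathcal N$ on $[a,b]$ is within $C(e^{-\nu(t-a)}+e^{-\nu(b-t)})$ of one of the phases $\gamma_V(\cdot+j)$.

\emph{Step 2: localization.} We claim that there are $n,\theta>0$ such that, for $V$ close to $V_*$, every minimizer on $[t-n,t+n]$ with $e_V\leq\theta$ is in $\mathcal N$ at time $t$. Otherwise, passing to the limit, we find a subaction $w$ for $V_*$ and a complete extremal $y$, of zero excess for $w$, which is not a time shift of $\gamma$. Since $w-w_U$ is bounded, $\int\Psi(y)\,dt<\infty$, and $y$ tends to $\Gamma$ at $\pm\infty$. The function $w-w_U$ is constant on $\Gamma$, so that $y$ also has zero excess for $w_U$. Thus $\Psi(y)\equiv0$, and $y$ is a time shift of $\gamma$ by the graph property. This contradiction proves the claim.

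It follows that $\gamma_V$ is the only complete curve of zero excess. It therefore carries the unique Mather measure, and it is the whole Aubry set.

\emph{Step 3: finite horizon.} Fix such a $V$. Comparing $y^T$ with a curve that joins $\gamma_V$ in time $1$ gives $e_V(y^T;[0,T])\leq C$. By Step~2, the times at which $y^T$ is outside $\mathcal N$ are covered by a bounded number of intervals of bounded length. By compactness, the same is true for any smaller neighborhood of $\gamma_V$. This settles the case of an autonomous closed orbit.

In the other cases, let $p$ be the period, with $p=1$ for a steady-state. Consider the maximal intervals on which $y^T$ stays in $\mathcal N$, and call them long if their length exceeds a large constant $n_1$. The complement of the long intervals has bounded measure.

Suppose that two long intervals, with midpoints $a<b$, correspond to the same phase. Join $y^T(a)$ to $y^T(b)$ along that phase. By optimality and Lemma~\ref{basic}(i), $e_V(y^T;[a,b])\leq Ce^{-\nu n_1}<\theta$. By Step~2, $y^T$ then stays in $\mathcal N$ on $[a+n,b-n]$, so that the two intervals coincide. There are thus at most $p$ long intervals.

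Choose one time $t_i$ between any two consecutive long intervals. Step~1 gives \eqref{turn} on the long intervals, and it holds on the rest after increasing $C$. The control and the adjoint state are smooth functions of $(t,y,\dot y)$, and so obey the same estimate. Both theorems are proved.
\end{proof}

\end{document}
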